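\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newcommand{\RR}{\mathbf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}

\title{Noncollapsing for capillary minimal graphs and a conjecture of Meeks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp noncollapsing estimate for capillary minimal graphs, in every dimension and for every acute contact angle: the capillary spherical cap tangent at any point lies below the graph. In particular, the mean curvature of the contact line controls its full second fundamental form. The estimate applies to all stable capillary cones in an explicit range of angles, and it has an analogue for the one-phase Bernoulli problem. For surfaces, the limiting estimate at a right angle holds with no bound on the slope. We use it to prove the conjecture of Meeks that the plane supports at most two disjoint minimal graphs with zero boundary values.
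\end{abstract}

\maketitle

\section{Introduction}

Write points of $\RR^{n+1}$ as $X=(z,x)\in\RR\times\RR^n$, and let $\RR^{n+1}_+=\{z>0\}$. A liquid occupying $E\subset\RR^{n+1}_+$ and resting on the wall $\{z=0\}$ has free energy
\[
\cA^\theta(E)=\cH^n(\partial^*E\cap\RR^{n+1}_+)-\cos\theta\,\cH^n(\partial^*E\cap\{z=0\}).
\]
The interface of a critical point is a minimal hypersurface meeting the wall at the angle $\theta$. The basic case is a subgraph $E=\{0<z<u(x)\}$. We call a continuous function $u:\RR^n\to[0,\infty)$ a \emph{minimal graph over the wall} if $W=\{u>0\}$ is nonempty, $u$ is smooth in $W$, and
\begin{equation}\label{eq:mse}
\Div\frac{Du}{\sqrt{1+|Du|^2}}=0\quad\text{in }W.
\end{equation}
No regularity of the contact line $\partial W$ is assumed. Let $M$ be the graph of $u$ over $W$, let $\nu$ be its upward unit normal, and put $y=\langle\nu,e_z\rangle$.

Suppose that $\Lip(u)\le\tan\theta$. At each $X\in M$ there is exactly one ball or half-space $B_X$ that is tangent to $M$ from below and meets the wall at the angle $\theta$. Its boundary has curvature
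\[
\varphi(X)=\frac{y-\cos\theta}{z}\ge0 .
\]
This depends only on the position and the tangent plane at $X$. Our main result says that $B_X$ never crosses the graph.

\begin{theo}\label{thm:main}
Let $n\ge2$ and $\theta\in(0,\frac\pi2)$, and let $u$ be a minimal graph over the wall with $\Lip(u)\le\tan\theta$. Then for every $X\in M$,
\[
B_X=\{Y:2\langle\nu(X),X-Y\rangle>\varphi(X)|X-Y|^2\}\subset\{z<u(x)\}.
\]
Consequently the principal curvatures of $M$ satisfy
\[
-\varphi\le\lambda_i\le(n-1)\varphi,\qquad |A|^2\le n(n-1)\varphi^2 .
\]
\end{theo}

The estimate is sharp: at every regular point of the contact line with contact angle $\theta$, the curvature in the conormal direction equals $-\varphi$.

\begin{coro}\label{cor:boundary}
In Theorem \ref{thm:main}, suppose that near $x_0\in\partial W$ the set $W$ is a $C^2$ domain and $u$ is $C^2$ up to $\partial W$, with $|Du(x_0)|=\tan\theta$. Let $\kappa_1,\dots,\kappa_{n-1}$ be the principal curvatures of $\partial W$ at $x_0$, counted positive when the dry side is convex, and let $H=\sum\kappa_i$. Then $H\ge0$,
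\[
-H\le\kappa_i\le(n-1)H,
\]
and $W$ contains the open ball of radius $1/H$ tangent at $x_0$ (a half-space if $H=0$).
\end{coro}

The motivation comes from regularity theory. The first bounds on the singular set of a capillary minimizer are due to Taylor \cite{Taylor} and De Philippis--Maggi \cite{DM}. Chodosh--Edelen--Li \cite{CEL} improved them by classifying cones. They showed that the singular set has dimension at most $n-4$, with better bounds for $\theta$ near $0$, $\frac\pi2$ or $\pi$. Building on Pacati--Tortone--Velichkov \cite{PTV}, Wang--Zhang \cite{WZ} obtained $n-5$ for all angles. Singular minimizing cones exist when $n=7$, for suitable angles, by Firester--Tsiamis--Wang \cite{FTW}.

A recurring difficulty in this work is a mismatch at the contact line. The boundary term in the stability inequality involves only $H$, while the one in Simons' identity is cubic in all of the $\kappa_i$; compare \cite[Section 3.2]{JS}. Corollary \ref{cor:boundary} shows that $H$ bounds all of the $\kappa_i$, with constants independent of the angle. The next result shows that this applies to every potential singularity model in an explicit range of angles.

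\begin{theo}\label{thm:cones}
Let $3\le n\le14$, and let $E\subset\RR^{n+1}_+$ be a cone that is stationary and stable for $\cA^\theta$, with nonempty interface that is smooth away from $0$. Suppose that
\[
0<\theta<\theta_n:=\pi\Big(1-\frac{n}{4\sqrt{n-1}}\Big).
\]
Then $E=\{0<z<u\}$ for a minimal graph over the wall with $\Lip(u)\le\tan\theta$. In particular Theorem \ref{thm:main} applies, and $-H\le\kappa_i\le(n-2)H$ on $\partial W\setminus\{0\}$.
\end{theo}

For instance, $\theta_5=67.5^\circ$ and $\theta_6>59^\circ$. Graphicality was known for minimizing cones with a non-explicit small angle \cite[Theorem 1.3]{CEL}. For $n=4$ and $|\cos\theta|>\frac13$, Wang--Zhang proved the related fact that $H$ has a sign.

We do not settle whether stable cones are flat for $n=5,6$ at all angles. The results above constrain such cones, but they do not by themselves lower the known bound on the singular set.

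\subsection{Relationship with disjoint minimal graphs}
As $\theta\to\frac\pi2$, the balls $B_X$ become centered on the wall. The conclusion of Theorem \ref{thm:main} then says that $u^2+|x|^2$ is convex. For surfaces this holds with no assumption on the slope.

\begin{theo}\label{thm:convex}
If $u$ is a minimal graph over the wall and $n=2$, then $u^2+|x|^2$ is convex on $\RR^2$.
\end{theo}

Meeks conjectured that at most two pairwise disjoint domains in $\RR^2$ can carry nonzero solutions of \eqref{eq:mse} with zero boundary values; see \cite{LW,Tkachev}. Li--Wang \cite{LW} proved that the number of such domains is bounded, and Spruck \cite{Spruck} obtained the bound two under additional hypotheses. To our knowledge the best general bound is three, due to Tkachev \cite{Tkachev}. Theorem \ref{thm:convex} gives the full conjecture.

\begin{theo}\label{thm:meeks}
Let $W_1,\dots,W_N\subset\RR^2$ be pairwise disjoint open sets. Suppose that each $W_i$ carries a solution $u_i\in C^2(W_i)\cap C(\overline{W_i})$ of the minimal surface equation with $u_i=0$ on $\partial W_i$ and $u_i\not\equiv0$. Then $N\le2$.
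\end{theo}

Two half-planes show that the bound is attained. No assumption is made on the growth of the $u_i$, or on the topology or regularity of the $W_i$.

\subsection{Relationship with the one-phase problem}
It was shown in \cite{CEL} that as $\theta\to0$ the functions $u/\tan\theta$ approximate minimizers of the Alt--Caffarelli functional. Together with the recent classification of one-phase cones \cite{OAI}, this gives flatness of minimizing capillary cones for $n\le6$ and small angles. The curvature bound of Theorem \ref{thm:main} has the following counterpart in this limit.

\begin{theo}\label{thm:onephase}
Let $v:\RR^n\to[0,\infty)$ satisfy $\Lip(v)\le1$ and be harmonic in $\{v>0\}$. Then
\[
D^2v\ge-\frac{1-|Dv|^2}{2v}\,I\quad\text{in }\{v>0\}.
\]
\end{theo}

This applies in particular to every entire minimizer of the Alt--Caffarelli functional. It resembles Hamilton's matrix Harnack inequality \cite{Hamilton}.

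\subsection{Organization}
Section 2 fixes notation. In Section 3 we prove Theorem \ref{thm:main}, Corollary \ref{cor:boundary} and Theorem \ref{thm:onephase}. We use the two-point maximum principle of Andrews \cite{Andrews} and Brendle \cite{Brendle}. That computation leaves a term with no sign here, and we control it by exchanging the two points of contact. Theorem \ref{thm:cones} is proved in Section 4. In Section 5 we prove Theorem \ref{thm:convex} by an Ahlfors--Yau Schwarz lemma argument \cite{Ahlfors,Yau}. We then deduce Theorem \ref{thm:meeks} by Carleman's method on the surface. Growth estimates on the surface also underlie \cite{LW,Tkachev}; the new input is Lemma \ref{lem:arc}.

\section{Preliminaries}

\subsection{Notation}
We set $A(V,V')=\langle D_VV',\nu\rangle$, so that $D\nu=-A$. In graph coordinates $A=yD^2u$, and the induced metric is $I+Du\otimes Du$. Let $T$ be the tangential part of $e_z$. On a minimal hypersurface,
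\begin{equation}\label{eq:basic}
\nabla z=T,\quad \nabla y=-AT,\quad |T|^2=1-y^2,\quad \Delta X=0,\quad \Delta\nu=-|A|^2\nu .
\end{equation}
We write $G=\{(u(x),x):x\in\RR^n\}$ for the whole graph, including its dry part.

\subsection{Second variation on cones}
Let $E$ be as in Theorem \ref{thm:cones}. Let $M$ be its interface, $\nu$ the outward normal, and $\Sigma=M\cap S^n$. Then $y=\cos\theta$ on $\partial\Sigma$, and
\[
\Delta_\Sigma z=-(n-1)z,\qquad \Delta_\Sigma y=-|A|^2y .
\]
Let $f$ be Lipschitz on $\Sigma$ and vanish on $\partial\Sigma$. Since $z$ is a positive Dirichlet eigenfunction,
\begin{equation}\label{eq:poincare}
\int_\Sigma|\nabla f|^2\ge(n-1)\int_\Sigma f^2 .
\end{equation}
By \cite[Proposition 3.1]{CEL}, stability gives
\begin{equation}\label{eq:stable}
\int_\Sigma\big(|A|^2f^2-|\nabla f|^2\big)\le\Big(\frac{n-2}2\Big)^2\int_\Sigma f^2 .
\end{equation}

\section{The case of bounded slope}

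Fix $\gamma\in(0,\cos\theta)$ and put $\eta=y-\gamma$, so that $\eta\ge\cos\theta-\gamma>0$. For $X\in M$ and $P\in G\setminus\{X\}$, define
\[
q(X,P)=\frac{2z(X)\langle\nu(X),X-P\rangle}{\eta(X)\,|X-P|^2}.
\]
Let $Q$ be the supremum of $q$ over all such pairs and over \emph{all} minimal graphs over the wall with $\Lip(u)\le\tan\theta$. We will show that $Q\le1$. Until the end of Section \ref{sec:one}, suppose instead that $Q>1$.

\subsection{An extremal configuration}

\begin{lemm}\label{lem:extremal}
The number $Q$ is finite. Moreover, there are an admissible $u$ and a point $X\in M$ with the following property. Let $R=z(X)/(Q\eta(X))$, and let $B$ be the open ball of radius $R$ centered at $X-R\nu(X)$. Then $B\subset\{z<u(x)\}$, and one of the following holds:
\begin{enumerate}
\item $\partial B$ is tangent to $M$ at a second point $P\ne X$, and $z(P)\ge z(X)$;
\item $-1/R$ is the least principal curvature of $M$ at $X$.
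\end{enumerate}
\end{lemm}

\begin{proof}
Horizontal translations and dilations preserve $q$ and the admissible class, so we may normalize $X=(1,0)$. The Lipschitz bound makes \eqref{eq:mse} uniformly elliptic. Hence $u$ has uniform $C^k$ bounds in a fixed neighborhood of $0$, which bounds $q$ for $P$ near $X$. For the remaining $P$ we use $q\le2/(\eta|X-P|)$. Thus $Q<\infty$.

Along a normalized maximizing sequence the points $P_j$ stay bounded. A subsequence of the $u_j$ converges to an admissible $u$, locally uniformly and smoothly on $\{u>0\}$. Since $q\le Q$ for $u$, the ball $B$ misses $G$. It contains points just below $X$, so it lies below $G$. If $P_j\to X$, then $A(e,e)=-1/R$ for some unit vector $e$, and (2) holds. Otherwise we may assume $P_j\to P\in(G\cap\partial B)\setminus\{X\}$.

Let $h=z(X)-Ry(X)$ be the height of the center of $B$. Then
\begin{equation}\label{eq:center}
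h+\gamma R=(Q-1)R\,\eta(X)>0 .
\end{equation}
The cone $\{z-z(P)>\tan\theta\,|x-x(P)|\}$ lies above $G$, so it misses $B$. Therefore the outward normal of $B$ at $P$ has vertical component at least $\cos\theta$. That is,
\[
z(P)\ge h+R\cos\theta>0 .
\]
Hence $P\in M$, and $\partial B$ is tangent to $M$ at $P$.

We now exchange the two points. Since $Ry=z-h$ at both of them,
\[
\frac{z(P)}{z(P)-(h+\gamma R)}=q(P,X)\le Q=\frac{z(X)}{z(X)-(h+\gamma R)},
\]
and both denominators are positive. By \eqref{eq:center}, this gives $z(P)\ge z(X)$.
\end{proof}

\subsection{Two points of contact}

\begin{lemm}\label{lem:two}
Alternative (1) of Lemma \ref{lem:extremal} is impossible.
\end{lemm}

\begin{proof}
Regard $R=z/(Q\eta)$ as a function on $M$. The function
\[
Z(X',P')=\tfrac12|P'-X'|^2+R(X')\langle\nu(X'),P'-X'\rangle
\]
is nonnegative on $M\times M$ and vanishes at $(X,P)$. Write $\nu=\nu(X)$, $\nu_P=\nu(P)$ and
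\[
d=P-X=R(\nu_P-\nu),\qquad \sigma=1-\langle\nu,\nu_P\rangle>0 .
\]
Then $\langle\nu,d\rangle=-R\sigma$ and $|d|^2=2R^2\sigma$. Choose a principal orthonormal frame $e_i$ at $X$, and set
\[
b_i=1+R\lambda_i\ge0,\qquad w_i=-\frac{\langle d,e_i\rangle}{R\sigma},\qquad t_i=\frac{T_i}{\eta},\qquad \mu=1-\frac1Q\in(0,1).
\]
The inequality $z(P)\ge z(X)$ reads $-R\sigma(w\cdot T+y)\ge0$. Hence
\begin{equation}\label{eq:sign}
w\cdot t<0 .
\end{equation}

The vanishing of the first derivatives of $Z$ in $X'$ gives $\partial_iR=b_iw_i$. On the other hand, \eqref{eq:basic} gives $\partial_iR=t_i(b_i-\mu)$. Therefore
\begin{equation}\label{eq:first}
b_i(t_i-w_i)=\mu t_i .
\end{equation}

At $P$ we use the reflection of the frame $e_i$ across $d^\perp$, namely $f_i=e_i+w_i(\nu_P-\nu)$. In the corresponding normal coordinates, \eqref{eq:basic} and minimality give, at $(X,P)$,
\begin{align*}
\Delta_{X'}Z&=n+R\sigma\Big(R|A|^2-\Delta R+2\sum\lambda_ib_iw_i^2\Big),\\
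\Delta_{P'}Z&=n,\\
\partial_{X'_i}\partial_{P'_i}Z&=-b_i\langle e_i-w_i\nu,f_i\rangle=-b_i .
\end{align*}
The last equality uses $e_i-w_i\nu=f_i-w_i\nu_P$. Since $\sum b_i=n$, the inequality $\sum(\partial_{X'_i}+\partial_{P'_i})^2Z\ge0$ becomes
\[
\Delta R\le R|A|^2+2\sum\lambda_ib_iw_i^2 .
\]
Computing directly from $R=z/(Q\eta)$, we also have
\[
\Delta R=\frac y\eta R|A|^2+2\sum\lambda_it_i\,\partial_iR\ge R|A|^2+2\sum\lambda_ib_iw_it_i .
\]
These two inequalities and \eqref{eq:first} give $\sum\lambda_iw_it_i\le0$. Equivalently, $\sum b_iw_it_i\le w\cdot t$. But \eqref{eq:first} also gives
\[
\sum b_iw_it_i=\sum b_iw_i^2+\mu\,w\cdot t\ge\mu\,w\cdot t .
\]
Thus $(1-\mu)\,w\cdot t\ge0$, contradicting \eqref{eq:sign}.
\end{proof}

\subsection{One point of contact}\label{sec:one}

\begin{lemm}\label{lem:one}
Alternative (2) of Lemma \ref{lem:extremal} is impossible.
\end{lemm}

\begin{proof}
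In this proof $z,y,T,\nu$ denote values at $X$. Put $K=1/R$, so that $zK=Q(y-\gamma)$. Near $X$, write $M$ as $\{X+\xi+f(\xi)\nu:\xi\in T_XM\}$, where $D^2f(0)=\operatorname{diag}(\lambda_i)$ and $\lambda_1=-K$. Since $M$ misses $B$, we have $f\ge-\frac K2|\xi|^2-O(|\xi|^4)$, and so $f_{111}(0)=0$. Put
\[
g_i=f_{11i}(0),\qquad f_4=f_{1111}(0).
\]
The minimal surface equation for $f$ gives $\Delta f=\sum\lambda_i^3\xi_i^2+O(|\xi|^3)$. Hence, at $0$,
\begin{equation}\label{eq:jets}
\sum_if_{jii}=0,\qquad \sum_if_{11ii}=-2K^3 .
\end{equation}

In these coordinates the inequality $q\le Q$ reads
\begin{equation}\label{eq:pair}
Z(\xi)\,k(\xi,\xi')\le\Psi(\xi),
\end{equation}
where
\begin{gather*}
Z(\xi)=z+T\cdot\xi+yf(\xi),\qquad \Psi=Q\Big(y-T\cdot Df-\gamma\sqrt{1+|Df|^2}\Big),\\
k(\xi,\xi')=\frac{2\big(f(\xi)-f(\xi')-Df(\xi)\cdot(\xi-\xi')\big)}{|\xi-\xi'|^2+(f(\xi)-f(\xi'))^2}.
\end{gather*}
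As $\xi'\to\xi$ in the direction $e_1$, the quotient $k$ tends to $k_0=-f_{11}/(1+f_1^2)$. So $\Phi=\Psi-Zk_0$ is nonnegative and vanishes at $0$.

The condition $\Phi_1(0)=0$ reads $(Q-1)KT_1=0$, so $T_1=0$. The second derivatives at $0$ are
\begin{equation}\label{eq:Phi}
\Phi_{ii}=-Q\Big(\sum_jT_jf_{jii}+\gamma\lambda_i^2\Big)-Ky\lambda_i+2T_ig_i+z\big(f_{11ii}+2K^3\delta_{i1}\big).
\end{equation}
Summing and using \eqref{eq:jets}, we get $\Delta\Phi(0)=2g\cdot T-Q\gamma|A|^2$. Since $D^2\Phi(0)\ge0$,
\begin{equation}\label{eq:upper}
0\le\Phi_{11}\le2g\cdot T .
\end{equation}

Next we apply \eqref{eq:pair} to $\xi=\varepsilon e_1$ and $\xi'=-\varepsilon e_1$. Taylor expansion gives
\[
k(\varepsilon e_1,-\varepsilon e_1)=K-\tfrac16f_4\varepsilon^2+O(\varepsilon^3),\qquad
k_0(\varepsilon e_1)=K-\big(\tfrac12f_4+K^3\big)\varepsilon^2+O(\varepsilon^3).
\]
Since $\Phi+Z(k_0-k)\ge0$, we obtain $3\Phi_{11}\ge2z(f_4+3K^3)$. By \eqref{eq:Phi} with $i=1$ and the identity $zK=Q(y-\gamma)$,
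\[
z(f_4+3K^3)=\Phi_{11}+Q\,g\cdot T+(Q-1)K^2y .
\]
Therefore $\Phi_{11}\ge2Q\,g\cdot T+2(Q-1)K^2y$. Since $g\cdot T\ge0$ and $Q>1$, this is strictly greater than $2g\cdot T$, contradicting \eqref{eq:upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:boundary}}
The three lemmas show that $Q\le1$ for every $\gamma\in(0,\cos\theta)$. Letting $\gamma\uparrow\cos\theta$, we find
\[
2\langle\nu(X),X-P\rangle\le\varphi(X)|X-P|^2\qquad(X\in M,\ P\in G).
\]
So $B_X$ misses $G$, and therefore lies below it. Letting $P\to X$ gives $\lambda_i+\varphi\ge0$. These $n$ nonnegative numbers have sum $n\varphi$. Hence $\lambda_i\le(n-1)\varphi$ and
\[
|A|^2+n\varphi^2=\sum(\lambda_i+\varphi)^2\le n^2\varphi^2 .
\]
This proves Theorem \ref{thm:main}.

For the corollary, let $e$ be the inward unit conormal of $M$ at $X_0=(0,x_0)$. At this point $z=0$, $y=\cos\theta$ and $T=\sin\theta\,e$. By \eqref{eq:basic}, $\varphi\to-A(e,e)$ as $X\to X_0$ in the direction $e$. The restriction of $A$ to $T_{x_0}\partial W$ has eigenvalues $\kappa_i\sin\theta$, so minimality gives $-A(e,e)=H\sin\theta$. In the limit we obtain $H\ge0$ and $\kappa_i\ge-H$, and hence $\kappa_i\le(n-1)H$. Finally, $B_X\cap\{z=0\}$ is a ball of radius $\sin\theta/\varphi(X)$ contained in $W$. These balls converge to the ball in the statement. \qed

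\subsection{Proof of Theorem \ref{thm:onephase}}
Let $\beta$ be the supremum of $-v\,v_{ee}+\frac12|Dv|^2$ over all admissible $v$, all points of $\{v>0\}$ and all unit vectors $e$. We must show that $\beta\le\frac12$.

After a translation and a rescaling, we may assume that the point is $0$ and that $v(0)=1$. Then $v$ is harmonic in $B_1$. By interior estimates and compactness, $\beta$ is finite and is attained by such a $v$ and some $e$.

Suppose that $\beta>\frac12$. Then $K=-v_{ee}(0)>0$, and $S=D^2v(0)+KI$ satisfies $S\ge0$ and $Se=0$. Put
\[
p=Dv(0),\qquad \xi(x)=e-\langle x,e\rangle\big(p-\langle p,e\rangle e\big),\qquad h=\frac{D^2v(\xi,\xi)}{|\xi|^2}.
\]
The function $F=-vh+\frac12|Dv|^2$ has a local maximum at $0$. At that point $Dh=Dv_{ee}$, and $DF=0$ gives $Dv_{ee}=Sp$. Expanding $h$ to second order,
\[
\Delta h(0)=-4\langle Dv_{ee},p-\langle p,e\rangle e\rangle+2S(p,p)=-2S(p,p).
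\]
Consequently, at $0$,
\[
\Delta F=-2\langle p,Dh\rangle-\Delta h+|D^2v|^2=|D^2v|^2\ge K^2>0 .
\]
This is impossible at a local maximum. \qed

\section{The case of stable cones}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
We first show that $y\ge\cos\theta$ on $\Sigma$. Put $\beta=\frac{\pi}{2(\pi-\theta)}\in(0,1)$. For $s\in[0,\pi-\theta]$ define $F(-\cos s)=\cos\beta s$. Then $F$ is smooth on $[-1,\cos\theta]$, vanishes only at $\cos\theta$, and solves
\[
(1-y^2)F''-yF'+\beta^2F=0 .
\]
It is also concave, because $F'=-\beta\sin(\beta s)/\sin s$ is decreasing in $s$.

Extend $F$ by zero to $[-1,1]$ and let $f=F(y)$. This function is Lipschitz and vanishes on $\partial\Sigma$. Since $|\nabla y|^2\le(1-y^2)|A|^2$, on $\{f>0\}$ we have
\[
\Delta_\Sigma f=F''|\nabla y|^2-yF'|A|^2\ge-\beta^2|A|^2f .
\]
Multiply by $(f-\delta)_+$, integrate, and let $\delta\downarrow0$. This gives $\int|\nabla f|^2\le\beta^2\int|A|^2f^2$. By \eqref{eq:stable} and \eqref{eq:poincare},
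\[
\Big(\frac{n-2}2\Big)^2\int f^2\ge(\beta^{-2}-1)\int|\nabla f|^2\ge(\beta^{-2}-1)(n-1)\int f^2 .
\]
If $f\not\equiv0$, then $\beta^{-2}\le n^2/(4(n-1))$, which is equivalent to $\theta\ge\theta_n$. Hence $f\equiv0$ and $y\ge\cos\theta$.

It follows that $\langle V,\nu\rangle>0$ on $M$ whenever $V=(V_z,V')$ satisfies $V_z>\tan\theta\,|V'|$. A ray in such a direction can cross $M$ only by leaving $E$. So if $Y\in\RR^{n+1}_+\setminus E$, then all of these rays from $Y$ miss $E$. Define $u(x)=\sup\{z:(z,x)\in E\}$, with $u(x)=0$ if the set is empty. We conclude that $u$ is finite, that $\Lip(u)\le\tan\theta$, and that $E=\{0<z<u\}$.

Now apply Corollary \ref{cor:boundary}. The radial principal curvature of $\partial W$ vanishes, so the upper bound improves to $\kappa_i\le(n-2)H$.
\end{proof}

\section{The case $n=2$ with arbitrary slope}

\subsection{Proof of Theorem \ref{thm:convex}}
Let $\pm k$, with $k\ge0$, be the principal curvatures of $M$, and put $Q=zk/y$. We claim that $Q\le1$.

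Where $k>0$ we have the classical identity $\Delta\log k=-2k^2$. Since $|\nabla y|^2=k^2(1-y^2)$, the identities \eqref{eq:basic} give
\[
\Delta\log y=-2k^2-\frac{k^2(1-y^2)}{y^2},\qquad \Delta\log z=-\frac{1-y^2}{z^2},\qquad \Delta\log(1+y)=-k^2 .
\]
Fix $\varepsilon\in(0,1)$ and put $Q_\varepsilon=Q(1+y)^{-\varepsilon}$. Then
\begin{equation}\label{eq:schwarz}
z^2\Delta\log Q_\varepsilon=(1-y^2)(Q^2-1)+\varepsilon y^2Q^2\ge\varepsilon Q^2\qquad\text{where }Q^2\ge\frac1{1-\varepsilon}.
\end{equation}

The function $\varrho=(1+|X|^2)/(2z)$ is proper on $M$, and $\varrho\ge\max\{1,|X|/2\}$. Writing $X^\top$ for the tangential part of $X$, we have
\[
z\nabla\varrho=X^\top-\varrho T,\qquad z^2\Delta\varrho=2z-2\langle X^\top,T\rangle+2\varrho|T|^2 .
\]
Hence $z|\nabla\log\varrho|\le3$ and $z^2\Delta\log\varrho\le10$.

For $L>0$ put $D=L-\log\varrho$, and consider a point where $Q_\varepsilon D$ attains a positive maximum on the compact set $\{D\ge0\}$. At this point either $Q^2<1/(1-\varepsilon)$, or \eqref{eq:schwarz} gives $\varepsilon Q^2\le10/D+9/D^2$. Since $D\le L$ and $Q_\varepsilon\le Q$, we obtain
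\[
Q_\varepsilon\cdot(L-\log\varrho)\le\max\Big\{\frac{L}{\sqrt{1-\varepsilon}},\ \sqrt{\frac{10L+9}{\varepsilon}}\Big\}\quad\text{on }M.
\]
Divide by $L$, let $L\to\infty$, and then let $\varepsilon\to0$. This proves the claim.

In graph coordinates, the claim gives $uD^2u+Du\otimes Du+I\ge0$. So $u^2+|x|^2$ is locally convex in $W$. At each point outside $W$ it is touched from below by $|x|^2$. Thus it is a continuous function with a local supporting affine function at every point, and such a function is convex. \qed

\begin{rema}
Some hypothesis on the slope is needed when $n=8$. The Bombieri--De Giorgi--Giusti graph \cite{BDG} grows superlinearly and is positive exactly on one side of the Simons cone. If its positive part satisfied the conclusion of Theorem \ref{thm:convex}, then by \eqref{eq:ball} below and rescaling, the closure of that side would contain a half-space.
\end{rema}

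\subsection{Slices by spheres}
Fix $X=(u(x),x)\in M$, and put
\[
\zeta=x+u(x)Du(x),\qquad R=u(x)\sqrt{1+|Du(x)|^2}.
\]
The supporting plane inequality for $u^2+|x|^2$ at $x$ reads
\begin{equation}\label{eq:ball}
u(p)^2\ge R^2-|p-\zeta|^2\qquad\text{for all }p .
\end{equation}
So the open ball $D_X$ with center $(0,\zeta)$ and radius $R$ lies in $\{|z|<u\}$. It is tangent to $M$ at $X$. For $\omega>0$ define
\[
\mu(\omega)=\begin{cases}2/\omega,&\omega<3/2,\\ 2.1/\omega,&\omega\ge3/2.\end{cases}
\]

\begin{lemm}\label{lem:arc}
Let $n=2$, and let $u$ be a minimal graph over the wall with $u(0)=0$. Suppose that $W\cap S^1$ is a nonempty proper subset of $S^1$, of length $\omega$. Then $M$ is transverse to $S^2$, and the curve $\Gamma=M\cap S^2$ satisfies
\[
\int_\Gamma\dot z^2\,ds\ge\mu(\omega)^2\int_\Gamma z^2\,ds,
\]
where the dot denotes differentiation in arclength.
\end{lemm}

\begin{proof}
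\emph{Step 1: parametrization.}
Let $X\in\Gamma$. Since $0\notin D_X$, we have $|\zeta|\ge R>0$. As $z(X)>0$, the normal $\nu=(X-(0,\zeta))/R$ is not parallel to $X$. This proves transversality.

The set $D_X\cap S^2$ is a cap of radius $\rho\in(0,\frac\pi2)$ centered at a point $e(a)=(0,\cos a,\sin a)$ of the equator. Its boundary is tangent to $\Gamma$ at $X$. So along a suitably oriented component of $\Gamma$ there are smooth functions $a,\rho,t$ of arclength, with $|t|<\frac\pi2$, such that
\[
X=\cos\rho\;e(a)+\sin\rho\,\big(\sin t\;e'(a)+\cos t\;e_z\big),\qquad \dot X=\cos t\;e'(a)-\sin t\;e_z .
\]
In particular $z=\sin\rho\cos t$ and $\dot z=-\sin t$. Differentiating the first formula and comparing with the second gives
\begin{equation}\label{eq:ode}
\dot\rho=-\dot a\sin t,\qquad 1=\dot a\cos\rho\cos t+\dot t\sin\rho .
\end{equation}
The curve avoids each of the open caps, so $\langle\ddot X,e(a)\rangle\le0$. Differentiating the identity $\langle\dot X,e(a)\rangle=0$ shows that $\langle\ddot X,e(a)\rangle=-\dot a\cos t$. Hence $\dot a\ge0$.

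The intervals $(a-\rho,a+\rho)$ project into $W\cap S^1\ne S^1$. Their union along the component is therefore an interval of length at most $\omega$. If the component were closed, $a$ would be constant. Then $\dot t>0$ everywhere by \eqref{eq:ode}, which is impossible. So the component is an open arc. It suffices to prove the inequality on one such arc. For this arc put
\[
\ell=\int ds,\qquad J=\int\dot z^2\,ds,\qquad I=\int z^2\,ds,\qquad k=\sup\sin\rho .
\]

\emph{Step 2: two bounds on the length.}
We claim that
\begin{equation}\label{eq:length}
\ell\le\frac\pi2\Big(\omega-\frac{k^3}3\Big),\qquad \ell-\frac34J\le\omega .
\end{equation}
Take a compact subarc $[s_1,s_2]$, write $\rho_j=\rho(s_j)$, and set
\[
b=\int_{s_1}^{s_2}\dot a\cos\rho\,ds+\sin\rho_1+\sin\rho_2 .
\]
By Step 1, $\omega\ge\int_{s_1}^{s_2}\dot a\,ds+\rho_1+\rho_2$. Let $\chi(\rho)=\rho-\sin\rho$, so that $\chi(\rho)\ge\frac16\sin^3\rho$. By \eqref{eq:ode}, $|\frac d{ds}\chi(\rho)|\le(1-\cos\rho)\dot a$. Therefore, for every $s\in[s_1,s_2]$,
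\begin{equation}\label{eq:b}
\omega-b\ge\int_{s_1}^{s_2}(1-\cos\rho)\dot a\,ds+\chi(\rho_1)+\chi(\rho_2)\ge2\chi(\rho(s))\ge\tfrac13\sin^3\rho(s).
\end{equation}

The equations \eqref{eq:ode} also give the identities
\begin{align*}
1&=\dot a\cos\rho\,(\cos t+t\sin t)+\tfrac{d}{ds}(t\sin\rho),\\
1-\tfrac34\sin^2t&=\dot a\cos\rho\,U(t)+\tfrac{d}{ds}\big(V(t)\sin\rho\big),
\end{align*}
where
\[
U=\cos t+\tfrac58t\sin t-\tfrac38\sin^2t\cos t,\qquad V=\tfrac58t+\tfrac38\sin t\cos t .
\]
For $|t|\le\frac\pi2$ we have $\cos t+t\sin t\le\frac\pi2$. The function $V$ is odd and increasing, so $|V|\le\frac{5\pi}{16}<1$.

We also have $U\le1$. Indeed, $U$ is even, and on $(0,\frac\pi2]$
\[
\frac{1-U}{\sin t}=\tan\frac t2+\frac3{16}\sin2t-\frac58t .
\]
The right side has derivative $\cos t\,(3\cos^2t+3\cos t-4)/(4+4\cos t)$, so it first increases and then decreases. Its values at the endpoints are $0$ and $1-\frac{5\pi}{16}>0$, so it is nonnegative.

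Integrating the two identities, we obtain
\[
s_2-s_1\le\tfrac\pi2b,\qquad \int_{s_1}^{s_2}\big(1-\tfrac34\dot z^2\big)\,ds\le b .
\]
Now use \eqref{eq:b} and exhaust the arc. This proves \eqref{eq:length}.

\emph{Step 3: conclusion.}
The arc has finite length and is closed in the open hemisphere, so $z\to0$ at both ends. Wirtinger's inequality gives $J/I\ge\pi^2/\ell^2$. By \eqref{eq:length} this is at least $4/\omega^2$, which settles the case $\omega<\frac32$. It also settles the case $\ell\le1.49\,\omega$, since $\pi/1.49>2.1$.

Suppose then that $\omega\ge\frac32$ and $\ell>1.49\,\omega$. If $k\ge\frac5{12}\omega$, then $k^3/3\ge0.054\,\omega$, and \eqref{eq:length} gives $\ell\le\frac\pi2(0.946)\,\omega<1.49\,\omega$. Hence $k<\frac5{12}\omega$. The second inequality in \eqref{eq:length} gives
\[
J>0.65\,\omega,\qquad \ell-J\le\omega-\tfrac14J<0.84\,\omega .
\]
Since $z^2=\sin^2\rho\,(1-\dot z^2)$, we have $I\le k^2(\ell-J)$. Therefore
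\[
\frac JI\ge\frac{0.65}{0.84}\cdot\frac{144}{25\,\omega^2}>\frac{4.45}{\omega^2}>\mu(\omega)^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:meeks}}
Suppose that $N\ge3$, and keep the first three solutions. After changing signs, replacing $W_i$ by $\{u_i>0\}$ and extending $u_i$ by zero, we have three minimal graphs over the wall with disjoint positivity sets. Let $M_i$ be the corresponding surfaces. Since $\RR^2$ is connected, we may choose the origin outside $W_1\cup W_2\cup W_3$.

By the maximum principle, every component of $W_i$ is unbounded. So for all large $r$, each $W_i$ meets the circle of radius $r$ in a nonempty proper subset. Let $\omega_i(r)$ be its angular measure. Then $\sum\omega_i(r)\le2\pi$.

Put $\omega_0=2\pi/3$. For every $\omega>0$,
\[
\mu(\omega)\ge\frac{2.1}{\omega_0}\Big(2-\frac\omega{\omega_0}\Big).
\]
To see this, put $\tau=\omega/\omega_0$. The inequality reads $\omega\mu(\omega)\ge2.1\,\tau(2-\tau)$. The right side never exceeds $2.1$. When $\omega<\frac32$ we have $\tau<0.72$, and it is less than $2$. Summing over $i$,
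\begin{equation}\label{eq:sum}
\sum_{i=1}^3\mu(\omega_i(r))\ge\frac{6.3}{\omega_0}=\frac{9.45}{\pi}>3 .
\end{equation}

Let $\mathcal E_i(r)=\int_{M_i\cap B_r}|\nabla z|^2$, where $B_r\subset\RR^3$ is centered at the origin. This is positive for large $r$. Choose a cutoff $\psi$ on $\RR^2$ that equals $1$ on $\{|x|\le r\}$, is supported in $\{|x|\le2r\}$, and satisfies $|D\psi|\le2/r$. Test \eqref{eq:mse} with $\psi\min\{(u_i-\delta)_+,r\}$ and let $\delta\downarrow0$. This gives
\begin{equation}\label{eq:growth}
\mathcal E_i(r)\le\int_{\{|x|<r,\ 0<u_i<r\}}\frac{|Du_i|^2}{\sqrt{1+|Du_i|^2}}\,dx\le r\int|D\psi|\le8\pi r^2 .
\end{equation}

Now let $\Gamma=M_i\cap\partial B_r$, and let $\partial_{\mathbf n}$ be the outward conormal derivative along it. The function $z$ is harmonic on $M_i$. Integrating by parts against $(z-\delta)_+$ and letting $\delta\downarrow0$ gives $\mathcal E_i(r)\le\int_\Gamma z|\partial_{\mathbf n}z|$. By Lemma \ref{lem:arc}, rescaled to radius $r$, and the Cauchy--Schwarz inequality,
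\[
\mathcal E_i(r)\le\frac r{\mu(\omega_i)}\Big(\int_\Gamma\dot z^2\Big)^{1/2}\Big(\int_\Gamma(\partial_{\mathbf n}z)^2\Big)^{1/2}\le\frac r{2\mu(\omega_i)}\int_\Gamma|\nabla z|^2 .
\]
Since $|\nabla|X||\le1$, the coarea formula gives $\int_\Gamma|\nabla z|^2\le\mathcal E_i'(r)$ for almost every $r$. By \eqref{eq:sum},
\[
\frac d{dr}\log(\mathcal E_1\mathcal E_2\mathcal E_3)\ge\frac{18.9}{\pi r}\qquad\text{for almost every large }r .
\]
The $\mathcal E_i$ are nondecreasing, so $\mathcal E_1\mathcal E_2\mathcal E_3\ge c\,r^{18.9/\pi}$ for some $c>0$ and all large $r$. Since $18.9/\pi>6$, this contradicts \eqref{eq:growth}. \qed

\end{document}
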